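\documentclass[a4paper]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Stwo}{\boldsymbol{\Sigma}^1_2}
\newcommand{\E}{\mathrel{E}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

\title[The classification of pointwise function spaces]{Pointwise function spaces over Polish spaces\\ are unclassifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

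\begin{document}

\begin{abstract}
Let $E$ be a $\Stwo$ equivalence relation on a Polish space. We attach to each point $\alpha$, in a Borel way, a one-dimensional Polish space $X_\alpha$. Equivalent points receive homeomorphic spaces, whereas for inequivalent points not even $C_p(X_\alpha)$ and $C_p(X_\beta)$ are homeomorphic. Consequently, homeomorphism of Polish spaces, linear homeomorphism of their $C_p$-spaces, and homeomorphism of the countable powers of their $C_p$-spaces are complete $\Stwo$ equivalence relations. Already over one-dimensional compacta, the topological classification of the spaces $C_p(K)$ encodes every analytic equivalence relation. In the positive direction, first-level Borel isomorphic non-discrete analytic spaces have homeomorphic $C_p$-spaces.
\end{abstract}

\maketitle

\section{Introduction}

We write $C_p(X)$ for the real continuous functions on a Tychonoff space $X$, with the pointwise topology. When $K$ is compact, $C_w(K)$ is the Banach space $C(K)$ with its weak topology. The symbol $\cong$ stands for homeomorphism. Compacta and analytic spaces are metrisable. We regard Polish spaces as points of the Effros Borel space of non-empty closed subsets of $\R^\N$, and compacta as points of the hyperspace of the Hilbert cube.

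Kania and K\k{a}kol \cite{KK} proved that $C_p(K)\not\cong C_w(L)$ for all infinite compact spaces $K$ and $L$, and Krupski and Marciszewski \cite{KM26} extended this to Tychonoff spaces and normed spaces. Behind these theorems stands Arkhangel'ski\u{\i}'s problem of classifying the spaces $C_p(X)$ up to homeomorphism, uniform homeomorphism, or linear homeomorphism \cite{Ar90,Ar92}. By Milutin's theorem, all uncountable compacta have the same space $C_w(K)$. We ask how far the pointwise topology is from admitting such an answer.

The standard measure is Borel reducibility. An equivalence relation $E$ is \emph{Borel reducible} to $E'$ if some Borel map $\varphi$ satisfies
\[
 \alpha\E\beta\iff\varphi(\alpha)\mathrel{E'}\varphi(\beta).
\]
An equivalence relation in a given class is \emph{complete} if every equivalence relation in that class is Borel reducible to it. We use the class of analytic sets and the larger class $\Stwo$ of projections of coanalytic sets.

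Classifications are known in several special cases. All countable non-discrete metrisable spaces have homeomorphic $C_p$-spaces, by Dobrowolski, Gul'ko, and Mogilski \cite{DGM} and Cauty \cite{Cauty}. Baars and de Groot \cite{BG} gave the linear classification over zero-dimensional compacta. Gul'ko and Khmyleva \cite{GK} showed that $C_p(\R)\cong C_p([0,1])$. In the other direction, Marciszewski \cite{Ma00} proved that if $X$ and $Y$ are metrisable and $C_p(X)\cong C_p(Y)$, then $Y$ is a countable union of $G_\delta$-sets which embed in $X$.

On the descriptive side, Zielinski \cite{Zi} showed that homeomorphism of compacta has the complexity of the universal orbit equivalence relation of a Polish group action. By \cite{KL} it is therefore not complete analytic. Isomorphism of separable Banach spaces is complete analytic, by Ferenczi, Louveau, and Rosendal \cite{FLR}. Homeomorphism of Polish spaces is $\Stwo$, and to our knowledge its exact complexity has remained open; see \cite{FLR,Gao} for background. We know no earlier completeness theorem for $C_p$-spaces.

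Our main result gives one lower bound for all relations between homeomorphism of Polish spaces and homeomorphism of their function spaces.

\begin{theoremA}
Let $E$ be a $\Stwo$ equivalence relation on a Polish space $P$. There is a Borel map $\alpha\mapsto X_\alpha$ from $P$ to the one-dimensional Polish spaces such that the following are equivalent for $\alpha,\beta\in P$:
\begin{enumerate}
\item $\alpha\E\beta$;
\item $X_\alpha\cong X_\beta$;
\item $C_p(X_\alpha)\cong C_p(X_\beta)$;
\item $C_p(X_\alpha)^\N\cong C_p(X_\beta)^\N$.
\end{enumerate}
\end{theoremA}

For three of these relations the bound is exact.

\begin{corollaryB}
Each of the following is a complete $\Stwo$ equivalence relation between Polish spaces $X$ and $Y$:
\begin{enumerate}
\item $X\cong Y$;
\item $C_p(X)$ and $C_p(Y)$ are linearly homeomorphic;
\item $C_p(X)^\N\cong C_p(Y)^\N$.
\end{enumerate}
\end{corollaryB}

The version for compacta also covers the isomorphism problem for the free topological groups of Graev \cite{Gr}.

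\begin{theoremC}
Let $E$ be an analytic equivalence relation on a Polish space $P$. There is a Borel map $\alpha\mapsto K_\alpha$ from $P$ to the one-dimensional compacta such that the following are equivalent for $\alpha,\beta\in P$:
\begin{enumerate}
\item $\alpha\E\beta$;
\item the free topological groups of $K_\alpha$ and $K_\beta$ are topologically isomorphic;
\item $C_p(K_\alpha)$ and $C_p(K_\beta)$ are linearly homeomorphic;
\item $C_p(K_\alpha)\cong C_p(K_\beta)$.
\end{enumerate}
\end{theoremC}

Thus the topological classification of the spaces $C_p(K)$ contains the isomorphic classification of all separable Banach spaces, although the spaces $C_w(K_\alpha)$ are all linearly homeomorphic. It admits no Borel assignment of complete invariants which are orbits of a Polish group action. In particular, neither countable structures nor homeomorphism types of compacta can serve as such invariants. Dimension one is optimal, since by \cite{BG,DGM} the infinite zero-dimensional compacta give only two topological types of $C_p(K)$.

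The upper bound in Corollary~B(3) rests on the following positive result. We write $X\preceq Y$ if $X$ is a countable union of closed subspaces, each homeomorphic to a closed subspace of $Y$. A \emph{piecewise homeomorphism} is a bijection $X\to Y$ which restricts to a closed embedding on each member of some countable closed cover of $X$. For analytic spaces these are exactly the first-level Borel isomorphisms, by a theorem of Jayne and Rogers \cite{JR}.

\begin{theoremD}
Let $X$ and $Y$ be non-discrete analytic spaces.
\begin{enumerate}
\item If there is a piecewise homeomorphism $X\to Y$, then $C_p(X)\cong C_p(Y)$.
\item $C_p(X)^\N\cong C_p(Y)^\N$ if and only if $X\preceq Y$ and $Y\preceq X$.
\end{enumerate}
\end{theoremD}

We do not know whether the relation $C_p(X)\cong C_p(Y)$ is itself $\Stwo$ on all Polish spaces. For this relation Theorem~A is therefore a lower bound, which Corollary~B(3) shows to be exact on the spaces of the form $X\times\N$.

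The proof of Theorem~A encodes $E$ by translations of a compact group and makes the code topologically rigid with Cook's continuum, whose use in $C_p$-theory goes back to Pol \cite{Pol}. The code is recovered from $C_p(X_\alpha)$ by a refinement of the finite-support method of \cite{Ma00,Ok11,Kr13,KK}.

\section{Preliminaries}

Let $\N=\{1,2,\ldots\}$ and $\Delta=\{0,1\}^\N$. Our references are \cite{Ke} for descriptive set theory, \cite{Na} for continua, and \cite{En} for dimension theory. In Theorems~A and~C we may assume that $P=\Delta$: we transport $E$ by a Borel injection $P\to\Delta$ and extend it by equality.

A space $A$ is a \emph{factor} of $B$ if $B\cong A\times A'$ for some $A'$. If also $B\cong B^\N$, then $B\cong A^\N\times(A')^\N$. Hence
\begin{equation}\label{eq:swindle}
 A\times B\cong B\quad\text{whenever $A$ is a factor of $B$ and $B\cong B^\N$.}
\end{equation}

For a closed subset $F$ of a metrisable space $X$, let $C_p(X|F)$ consist of the members of $C_p(X)$ which vanish on $F$. If $F\ne\varnothing$, Dugundji's theorem gives a linear extension operator $e\colon C(F)\to C(X)$ such that each value $(ef)(x)$ is a finite convex combination of values of $f$, with points and coefficients independent of $f$. Consequently $C_p(X)\cong C_p(F)\times C_p(X|F)$; see \cite[Chapter~6]{vM}.

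Cook \cite{Cook} constructed a one-dimensional hereditarily indecomposable continuum $M$ with the following property: \emph{the only embedding of a non-degenerate subcontinuum of $M$ into $M$ is the inclusion.} We fix $M$ for the rest of the paper.

\begin{lemma}\label{lem:cook}
\begin{enumerate}
\item There is a Cantor set $C\subseteq M$ such that, for all $R,R'\subseteq C$, the space $M\setminus R$ is connected, contains a non-degenerate continuum, and is homeomorphic to a closed subspace of $M\setminus R'$ only if $R=R'$.
\item There are pairwise disjoint non-degenerate continua $M_\gamma\subseteq M$, $\gamma\in\Delta$, which depend continuously on $\gamma$ in the Hausdorff metric.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L$ be a composant of $M$, that is, the union of the proper subcontinua through a fixed point. It is dense and connected, and it is meagre because $M$ is indecomposable. Let $C$ be a Cantor set disjoint from $L$. Then $M\setminus R$ contains $L$, so it is connected and dense in $M$. An embedding of $M\setminus R$ into $M\setminus R'$ is the identity on $L$ by Cook's property, and hence everywhere. Its image $M\setminus R$ is dense in $M\setminus R'$. If the image is closed, then $R=R'$.

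(2) Let $\mu$ be a Whitney map: a continuous, strictly increasing function on the subcontinua of $M$ which vanishes on singletons. For $0<t<\mu(M)$, the family $\mu^{-1}(t)$ is compact and covers $M$. Its members are non-degenerate proper subcontinua, hence nowhere dense, so the family is uncountable. Intersecting subcontinua of $M$ are comparable by inclusion, so its members are pairwise disjoint. It remains to take a Cantor set in $\mu^{-1}(t)$.
\end{proof}

The next lemma is an instance of Fedorchuk's method of resolutions \cite{Fe}.

\begin{lemma}\label{lem:resolution}
There is a one-dimensional compactum $D$ whose non-degenerate components form a sequence $(N_k)$ of copies of $M$, such that $D\setminus\bigcup_kN_k$ is dense and every non-empty open subset of $D$ contains some $N_k$.
\end{lemma}

\begin{proof}
Let $(t_k)$ be a dense sequence of distinct points of $\Delta$, and let $(p_j)$ be dense in $M$. For $t\ne t_k$ put $\varphi_k(t)=p_j$, where $j$ is the first coordinate at which $t$ and $t_k$ differ. Let
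\[
 D=\{(t,m)\in\Delta\times M^\N: m_k=\varphi_k(t)\text{ whenever }t\ne t_k\}.
\]
This set is closed. Its fibre $N_k$ over $t_k$ is a copy of $M$, and all other fibres are singletons. The fibres are the components of $D$, and $\dim D=1$ by the Hurewicz theorem on dimension-lowering maps.

Given $(t_k,m)\in N_k$, we can let $t$ tend to $t_k$ through points outside $\{t_l:l\in\N\}$ so that $\varphi_k(t)\to m_k$. Hence the singleton fibres are dense. By compactness, an open set containing a fibre contains all nearby fibres, and therefore some $N_k$.
\end{proof}

\section{Proof of the main theorem}

We first show that a homeomorphism $C_p(X)\to C_p(Y)$ forces $Y\preceq X$. The point is to obtain closed pieces in place of the $G_\delta$ pieces of \cite{Ma00}.

Let $\phi\colon C_p(X)\to\R$ be continuous. We call $x_1\in X$ \emph{essential} for $\phi$ if there are $k\geqslant1$, points $x_2,\ldots,x_k$ such that $x_1,\ldots,x_k$ are distinct, non-empty open intervals $I_0,\ldots,I_k$ with rational endpoints, and rationals $a<b$, such that
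\begin{equation}\label{eq:essential}
\begin{aligned}
 f(x_1)\in I_0,\ f(x_2)\in I_2,\ \ldots,\ f(x_k)\in I_k&\implies\phi(f)\leqslant a,\\
 f(x_1)\in I_1,\ f(x_2)\in I_2,\ \ldots,\ f(x_k)\in I_k&\implies\phi(f)\geqslant b
\end{aligned}
\end{equation}
for every $f\in C(X)$.

\begin{lemma}\label{lem:essential}
The function $\phi$ is continuous for the topology of pointwise convergence on its set of essential points.
\end{lemma}

\begin{proof}
Fix $f_0\in C(X)$ and a compact interval $J$ with $\phi(f_0)$ in its interior. Choose a neighbourhood $U=\{f:f(x)\in B_x\text{ for }x\in F\}$ of $f_0$ with $\phi(U)\subseteq J$, where the $B_x$ are rational open intervals and $F$ is a finite set of least possible size. It suffices to show that each $x_1\in F$ is essential.

By minimality, some $g$ satisfies $g(x)\in B_x$ for $x\in F\setminus\{x_1\}$ and $\phi(g)\notin J$. Suppose that $\phi(g)>\max J$, and choose rationals with $\max J<a<b<\phi(g)$. Then $\phi>b$ on a basic neighbourhood $\{f:f(x_i)\in I_i,\ 1\leqslant i\leqslant k\}$ of $g$. We may assume that $F\subseteq\{x_1,\ldots,x_k\}$ and that $I_i\subseteq B_{x_i}$ whenever $x_i\in F\setminus\{x_1\}$. Now \eqref{eq:essential} holds with $I_0=B_{x_1}$. If $\phi(g)<\min J$, the same argument applies with the roles of $I_0$ and $I_1$ exchanged.
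\end{proof}

For a continuous map $h\colon C_p(X)\to C_p(Y)$ and $y\in Y$, let $S_h(y)$ be the set of essential points of $f\mapsto h(f)(y)$. The relation $Z$ below is modelled on the closed relations in \cite[Section~3]{KK}. Having two inequalities in \eqref{eq:essential} makes its first $X$-coordinate a function of $y$.

\begin{lemma}\label{lem:graphs}
Let $X$ and $Y$ be separable metrisable spaces and let $h\colon C_p(X)\to C_p(Y)$ be continuous. There is a countable family $\mathcal S_h$ of continuous maps from closed subsets of $Y$ into $X$ such that
\[
 S_h(y)\subseteq\{s(y):s\in\mathcal S_h,\ y\in\dom s\}\qquad(y\in Y).
\]
\end{lemma}

\begin{proof}
Let $\widehat X$ be a metrisable compactification of $X$, with a fixed countable base. Fix $k$, $I_0,\ldots,I_k$ and $a<b$ as above, and fix pairwise disjoint closures $V_1,\ldots,V_k$ of basic sets. There are countably many such choices. Let $Z$ consist of those $(y,x_1,\ldots,x_k)\in Y\times V_1\times\cdots\times V_k$ for which \eqref{eq:essential} holds for every $f\in C(\widehat X)$, with $\phi(f)=h(f|_X)(y)$. For a fixed $f$, failure of \eqref{eq:essential} is an open condition on the tuple. Hence $Z$ is closed.

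Suppose that $(y,x_1,\ldots,x_k)$ and $(y,x_1',\ldots,x_k')$ lie in $Z$ and $x_1\ne x_1'$. As the $V_i$ are disjoint, some $f\in C(\widehat X)$ satisfies $f(x_1)\in I_0$, $f(x_1')\in I_1$, and $f(x_i)=f(x_i')\in I_i$ for $i\geqslant2$. Then $b\leqslant\phi(f)\leqslant a$, a contradiction. Thus the projection of $Z$ to $Y\times V_1$ is the graph of a function $s$. Since the $V_i$ are compact, this graph is closed, $\dom s$ is closed, and $s$ is continuous.

We check that $s$ takes values in $X$. Suppose that $(y,x_1,\ldots,x_k)\in Z$ and $x_1\notin X$. Choose $f\in C(\widehat X)$ satisfying the first hypothesis in \eqref{eq:essential}. For each finite $F\subseteq X$, choose $f_F\in C(\widehat X)$ which agrees with $f$ on $F\cup\{x_2,\ldots,x_k\}$ and has $f_F(x_1)\in I_1$. Then $f_F|_X\to f|_X$ pointwise, whereas $\phi(f_F)\geqslant b>a\geqslant\phi(f)$. This contradicts the continuity of $h$.

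Let $\mathcal S_h$ consist of all the maps $s$ so obtained. Any points witnessing $x_1\in S_h(y)$ lie in suitable sets $V_1,\ldots,V_k$, and then $x_1=s(y)$.
\end{proof}

\begin{proposition}\label{prop:domination}
If $X$ and $Y$ are separable metrisable spaces and $C_p(X)^\N\cong C_p(Y)^\N$, then $X\preceq Y$ and $Y\preceq X$.
\end{proposition}

\begin{proof}
We have $C_p(X)^\N=C_p(X\times\N)$, and $Y\times\N\preceq X\times\N$ implies $Y\preceq X$. So it suffices to deduce $Y\preceq X$ from a homeomorphism $h\colon C_p(X)\to C_p(Y)$.

Fix $y\in Y$ and put $A=\bigcup\{S_{h^{-1}}(x):x\in S_h(y)\}$. By two applications of Lemma~\ref{lem:essential}, the function $g\mapsto g(y)=h(h^{-1}g)(y)$ is continuous for pointwise convergence on $A$. Hence $y\in A$, since otherwise a function equal to $1$ at $y$ could vanish on any given finite subset of $A$. It follows that $Y$ is covered by the closed sets
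\[
 Y_{s,t}=\{y\in\dom s:s(y)\in\dom t,\ t(s(y))=y\}\qquad(s\in\mathcal S_h,\ t\in\mathcal S_{h^{-1}}).
\]
The map $s$ is a homeomorphism of $Y_{s,t}$ onto $\{x\in\dom t:t(x)\in\dom s,\ s(t(x))=x\}$, which is closed in $X$.
\end{proof}

We now encode the equivalence relation.

\begin{proposition}\label{prop:code}
Let $E$ be a $\Stwo$ equivalence relation on $\Delta$. There are a zero-dimensional compact metrisable abelian group $G$ and a $\sigma$-compact set $R\subseteq\Delta\times G\times\Delta^2$ whose sections $R(\alpha,w)\subseteq\Delta^2$ have the following properties:
\begin{enumerate}
\item[(a)] $R(\alpha,0)=\{\alpha\}\times\Delta$;
\item[(b)] if $\alpha\E\beta$, there is $g\in G$ such that $R(\beta,w+g)=R(\alpha,w)$ for every $w\in G$;
\item[(c)] if $R(\beta,w)=\{\alpha\}\times\Delta$ for some $w\in G$, then $\alpha\E\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A\subseteq\Delta^3$ be a coanalytic set whose projection to the first two coordinates is $E$. The complement of $A$ is the projection of a $G_\delta$-subset of $\Delta^3\times\Delta$. Thus there is a $\sigma$-compact set $Q\subseteq\Delta^3\times\Delta$ with
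\[
 e\in A\iff(e,c)\in Q\text{ for every }c\in\Delta.
\]

For a zero-dimensional compactum $Z$, let $G(Z)$ be the group of finitely additive $\Z_2$-valued measures on the clopen subsets of $Z$, with the topology of setwise convergence. It is compact, metrisable and zero-dimensional. The Dirac measures $\delta_z$ depend continuously on $z$ and are linearly independent over $\Z_2$. Put $G=G(\Delta^3)$. The sum of the first two marginals is a continuous homomorphism $\partial\colon G\to G(\Delta)$, and $\partial\delta_{(\alpha,\beta,\zeta)}=\delta_\alpha+\delta_\beta$.

For $c\in\Delta$, let $H_c$ be the subgroup of $G$ generated algebraically by $\{\delta_e:(e,c)\in Q\}$. The set $\{(w,c):w\in H_c\}$ is $\sigma$-compact, being the union over $n\geqslant0$ of continuous images of the $\sigma$-compact sets $\{(e_1,\ldots,e_n,c):(e_i,c)\in Q\text{ for all }i\}$. By linear independence,
\begin{equation}\label{eq:intersection}
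 \bigcap_{c\in\Delta}H_c\text{ is the subgroup generated by }\{\delta_e:e\in A\}.
\end{equation}
Define
\[
 R(\alpha,w)=\{(\gamma,c)\in\Delta^2:\partial w=\delta_\alpha+\delta_\gamma\text{ and }w\in H_c\}.
\]
Then $R$ is $\sigma$-compact and (a) holds. If $\alpha\E\beta$, choose $e=(\alpha,\beta,\zeta)\in A$ and put $g=\delta_e$. This element lies in every $H_c$ and satisfies $\partial g=\delta_\alpha+\delta_\beta$, which gives (b).

Under the hypothesis of (c), we have $\partial w=\delta_\alpha+\delta_\beta$ and $w\in\bigcap_cH_c$. By \eqref{eq:intersection},
\[
 \delta_\alpha+\delta_\beta=\sum_{i=1}^n(\delta_{\alpha_i}+\delta_{\beta_i})
\]
for some pairs with $\alpha_i\E\beta_i$. Consider the $\Z_2$-linear functional on the span of the Dirac measures which sends $\delta_\gamma$ to $1$ exactly when $\gamma\E\alpha$. It vanishes on the right-hand side, so $\beta\E\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
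Take $G$ and $R$ from Proposition~\ref{prop:code}, and identify $\Delta^2$ with the Cantor set $C\subseteq M$ of Lemma~\ref{lem:cook}. Take $D$ from Lemma~\ref{lem:resolution}, and fix homeomorphisms $\iota_k\colon M\to N_k$. Put
\[
 X_\alpha=\Bigl\{(w,d)\in G\times D: d\notin\bigcup_k\iota_k(R(\alpha,w))\Bigr\}.
\]
Each $X_\alpha$ lies in the one-dimensional compactum $G\times D$ and contains a non-degenerate continuum, so it is one-dimensional.

The set $\mathbf X=\bigcup_\alpha\{\alpha\}\times X_\alpha$ has $\sigma$-compact complement in $\Delta\times G\times D$. It is therefore Polish, and there is a closed embedding $j\colon\mathbf X\to\R^\N$. Let $(z_i)$ be dense in $G\times(D\setminus\bigcup_kN_k)$. These points lie in every $X_\alpha$ and are dense there. The maps $\alpha\mapsto j(\alpha,z_i)$ are continuous, so $\alpha\mapsto j(\{\alpha\}\times X_\alpha)$ is Borel for the Effros structure.

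If $\alpha\E\beta$ and $g$ is as in (b), then $(w,d)\mapsto(w+g,d)$ is a homeomorphism of $X_\alpha$ onto $X_\beta$. Thus (1) implies (2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear.

Assume (4). Proposition~\ref{prop:domination} gives $X_\alpha\preceq X_\beta$. Apply the Baire category theorem to the closed subspace $X_\alpha\cap(\{0\}\times D)$. It has a non-empty relatively open subset whose closure admits a closed embedding into $X_\beta$. By Lemma~\ref{lem:resolution}, this subset contains $X_\alpha\cap(\{0\}\times N_k)$ for some $k$. Hence $M\setminus R(\alpha,0)$ is homeomorphic to a closed subspace of $X_\beta$.

That subspace is connected and non-degenerate, so it lies in $\{w\}\times N_l$ for some $w$ and $l$. Now $X_\beta\cap(\{w\}\times N_l)\cong M\setminus R(\beta,w)$. Lemma~\ref{lem:cook}(1) yields $R(\beta,w)=R(\alpha,0)$, and $\alpha\E\beta$ follows from (a) and (c).
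\end{proof}

\section{Proof of Theorem C}

We close the witnesses for $E$ under concatenation, in the spirit of the normal form of Louveau and Rosendal \cite{LR}. As in \cite{FLR}, Pe\l czy\'nski's decomposition method then turns mutual embeddings into isomorphisms.

Fix a tree $T$ on $\{0,1\}\times\{0,1\}\times\N$ such that $\alpha\E\beta$ if and only if some $\zeta\in\N^\N$ satisfies $(\alpha|m,\beta|m,\zeta|m)\in T$ for all $m$. Let $S$ be the countable forest whose nodes of level $m\geqslant1$ are the tuples
\[
 s=(j;u_0,\ldots,u_{n-1};z_1,\ldots,z_n),\qquad j,n\in\N,\quad u_i\in\{0,1\}^m,\quad z_i\in\N^m.
\]
The predecessors of $s$ are obtained by shortening all the $u_i$ and $z_i$ to a common length. We call $u_0$ the \emph{label} of $s$; an infinite branch then has a label in $\Delta$. Let $S_\alpha$ consist of the nodes for which $(u_{i-1},u_i,z_i)\in T$ for $1\leqslant i\leqslant n$, where $u_n=\alpha|m$. This set is closed under predecessors. Since $E$ is reflexive and transitive,
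\begin{equation}\label{eq:labels}
 \gamma\text{ labels an infinite branch of }S_\alpha\iff\gamma\E\alpha.
\end{equation}

By Freudenthal's theorem, $M$ is the inverse limit of a sequence of finite graphs $P_m$. Denote the projections by $\pi_m$. For a node $s$ of level $m$ and label $u$, let $P_s=\pi_m(\bigcup_{\gamma\supset u}M_\gamma)$, with $M_\gamma$ as in Lemma~\ref{lem:cook}(2). This is a compact subset of $P_m$, and we adjoin to it an isolated point $*$. The \emph{support} of $\xi\in\prod_{s\in S}(P_s\cup\{*\})$ is $\{s:\xi_s\ne*\}$. Let $K$ consist of those $\xi$ for which
\begin{itemize}
\item the support is a chain closed under predecessors, and
\item whenever $r$ precedes $s$ in the support, the bonding map sends $\xi_s$ to $\xi_r$.
\end{itemize}
Then $K$ is a compactum, with the point of empty support as its base point. Let $K_\alpha$ be the set of points of $K$ supported in $S_\alpha$.

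Replacing all coordinates outside $S_\alpha$ by $*$ is a retraction of $K$ onto $K_\alpha$, and the same construction applies to any subset of $S$ closed under predecessors. Whether a given node lies in $S_\alpha$ depends on finitely many coordinates of $\alpha$. Thus the retraction is jointly continuous in $(\alpha,\xi)$, and $\alpha\mapsto K_\alpha$ is continuous.

\begin{lemma}\label{lem:components}
The compactum $K_\alpha$ is one-dimensional and contains a copy of $M_\alpha$. Each of its subcontinua embeds in a finite graph or in some $M_\gamma$ with $\gamma\E\alpha$.
\end{lemma}

\begin{proof}
The support map $K_\alpha\to\{0,1\}^S$ is continuous, so each subcontinuum lies in one of its fibres. The fibre over the empty set is a point, and the fibre over a finite chain with last node $s$ is a copy of $P_s$. The fibre over an infinite branch with label $\gamma$ is a copy of
\[
 \Bigl\{p\in M:\pi_m(p)\in\pi_m\Bigl(\bigcup_{\gamma'\supset\gamma|m}M_{\gamma'}\Bigr)\text{ for every }m\Bigr\}.
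\]
Any such $p$ is a limit of points $p_m\in M_{\gamma_m}$ with $\gamma_m\to\gamma$, so this set is $M_\gamma$. The assertions follow from \eqref{eq:labels} and the Hurewicz theorem on dimension-lowering maps.
\end{proof}

\begin{lemma}\label{lem:retract}
As a pointed space, $K_\alpha$ is homeomorphic to the wedge $K_\alpha\vee K_\alpha$. If $\alpha\E\beta$, it is also homeomorphic to a retract of $K_\beta$.
\end{lemma}

\begin{proof}
The first assertion follows by separating the nodes with even and odd $j$. For the second, let $\zeta$ witness $\alpha\E\beta$. The map which acts on level $m$ by
\[
 (j;u_0,\ldots,u_{n-1};z_1,\ldots,z_n)\longmapsto(j;u_0,\ldots,u_{n-1},\alpha|m;z_1,\ldots,z_n,\zeta|m)
\]
preserves levels and labels. It is an order isomorphism of $S_\alpha$ onto a set $S'\subseteq S_\beta$ closed under predecessors. So $K_\alpha$ is homeomorphic to the set of points supported in $S'$, which is a retract of $K_\beta$.
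\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $F(B)$ denote the Graev free topological group of a pointed compactum $B$. Every continuous pointed map from $B$ to a topological group extends uniquely to a continuous homomorphism on $F(B)$. Hence $F(A\vee B)$ is the coproduct $F(A)*F(B)$. If $r\colon B\to A$ is a pointed retraction, then $F(B)\simeq F(A)*F(B/A)$, as in Okunev's method \cite{Ok90}. Indeed, the map $b\mapsto[b]\,r(b)$ and the map $a\mapsto a$, $[b]\mapsto b\,r(b)^{-1}$ induce mutually inverse continuous homomorphisms.

If $\alpha\E\beta$, Lemma~\ref{lem:retract} therefore gives a topological group $H$ with
\[
 F(K_\beta)\simeq F(K_\alpha)*H\simeq F(K_\alpha)*F(K_\alpha)*H\simeq F(K_\alpha)*F(K_\beta).
\]
By symmetry $F(K_\alpha)\simeq F(K_\beta)$, so (1) implies (2). Next, $C_p(B)$ is linearly homeomorphic to the product of $\R$ and the space of continuous homomorphisms $F(B)\to\R$ with the pointwise topology. So (2) implies (3), and clearly (3) implies (4).

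Assume (4), so that $K_\alpha\preceq K_\beta$ by Proposition~\ref{prop:domination}. By the Baire category theorem, a non-empty open subset of $M_\alpha$ embeds in $K_\beta$. This subset contains a non-degenerate continuum $L$. Since $M$ contains no arc, $L$ does not embed in a graph. By Lemma~\ref{lem:components}, it embeds in some $M_\gamma$ with $\gamma\E\beta$. Cook's property gives $L\subseteq M_\alpha\cap M_\gamma$. Hence $\gamma=\alpha$ and $\alpha\E\beta$.
\end{proof}

\section{Proofs of Theorem D and Corollary B}

Let $X$ be a non-discrete analytic space. As in \cite{GK}, the homeomorphisms will be built with the help of an auxiliary factor $W$. We choose $W$ and a class of sets $\Gamma$ as follows.
\begin{itemize}
\item \emph{Case 1: $X$ is $\sigma$-compact.} Let $W=C_p(\omega+1)$, and let $\Gamma$ be the class of $F_{\sigma\delta}$-sets.
\item \emph{Case 2: $X$ is not $\sigma$-compact.} Let $W=C_p(\N^\N)$, and let $\Gamma$ be the class of coanalytic sets.
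\end{itemize}
In both cases $W\cong W^\N$; in Case~1 this is the theorem of \cite{DGM,Cauty} quoted in the introduction. In Case~1, $X$ contains a closed copy of $\omega+1$. In Case~2 it contains a closed copy of $\N^\N$, by the Hurewicz theorem for analytic sets \cite[Section~21.F]{Ke}. Thus $W$ is a factor of $C_p(X)$, and
\begin{equation}\label{eq:absorb}
 C_p(X)\cong C_p(X)\times W.
\end{equation}

Put $J=(-1,1)^\N$. The next lemma is a parametrised substitute for the uniqueness theorem for absorbing sets \cite[Chapter~5]{vM}. The space $B$ in it need not be metrisable.

\begin{lemma}\label{lem:witness}
Let $B$ be a topological space, let $\pi\colon B\to\R^\N$ be continuous, and let $A\subseteq\R^\N\times J$ belong to $\Gamma$. Suppose that the set $\Omega=\{(b,u)\in B\times J:(\pi b,u)\in A\}$ contains every pair $(b,u)$ with $u_n\to0$. Then $\Omega\times W\cong B\times W$.
\end{lemma}

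\begin{proof}
\emph{Step 1: a normal form.} We choose a countable set $S$, a filter $\mathcal F$ on $S$, and closed sets $A_s$ such that
\[
 p\in A\iff\{s\in S:p\in A_s\}\in\mathcal F.
\]
In Case~1, write $A=\bigcap_i\bigcup_jA_{(i,j)}$ with closed sets increasing in $j$. Let $S=\N^2$, and let $\mathcal F$ consist of the sets which, for each $i$, contain $(i,j)$ for all large $j$. In Case~2, let $S=\N^{<\N}$. The complement of $A$ has the form $\bigcup_{\xi\in\N^\N}\bigcap_nU_{\xi|n}$, where the $U_s$ are open and decrease along branches. Let $A_s$ be the complement of $U_s$. A set belongs to $\mathcal F$ if every $\xi\in\N^\N$ has an initial segment all of whose extensions lie in that set.

Write $S$ as an increasing union of non-empty finite sets $S_n$, and put $I=\{(s,n):s\in S_n\}$. Let
\[
 V=\Bigl\{t\in(0,\infty)^I:\ \sup_nt(s,n)\to0\text{ along }\mathcal F\Bigr\},
\]
with the product topology. Individual suprema are allowed to be infinite.

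\emph{Step 2: $V$ is a factor of $W$.} Let $\Xi=\N$ in Case~1 and $\Xi=\N^\N$ in Case~2. We topologise $\Lambda=\Xi\cup I$ so that the points of $I$ are isolated. In Case~1, the basic neighbourhoods of $i\in\Xi$ are the sets $\{i\}\cup\{((i,j),n)\in I:j\geqslant j_0\}$. Then $\Lambda$ is countable, metrisable and non-discrete, so $C_p(\Lambda)\cong W$. In Case~2, the $k$th basic neighbourhood of $\xi$ consists of all $\xi'\supset\xi|k$ and all $(s,n)\in I$ with $s\supseteq\xi|k$. Then
\[
 \xi\mapsto(2\xi_1,2\xi_2,\ldots),\qquad((s_1,\ldots,s_k),n)\mapsto(2s_1,\ldots,2s_k,2n-1,1,1,\ldots)
\]
is a closed embedding of $\Lambda$ into $\N^\N$. In both cases $C_p(\Lambda|\Xi)^\N$ is a factor of $W^\N\cong W$.

By Anderson's theorem $\R^\N\cong\ell_2$, so this factor is homeomorphic to the space of continuous maps $\Lambda\to\ell_2$ which vanish on $\Xi$, viewed as a subspace of $\ell_2^I$. By Klee's theorem, for every $\varepsilon>0$ there is a homeomorphism $\ell_2\to\ell_2\setminus\{0\}$ which is the identity outside the ball of radius $\varepsilon$. Both theorems can be found in \cite{BP}. Enumerate $I$, and apply such a homeomorphism with $\varepsilon=1/l$ in the $l$th coordinate. Finite subsets of $I$ are closed in $\Lambda$, so continuity at the points of $\Xi$ is neither lost nor gained. We obtain the space of continuous maps $\Lambda\to\ell_2$ which vanish exactly on $\Xi$. In polar coordinates this is the product of $V$ and the $I$th power of the unit sphere.

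\emph{Step 3: $\Omega\times V\cong B\times J\times V$.} Give $\R^\N\times J$ the metric
\[
 \sum_i2^{-i}\min\{1,\abs{a_i-a_i'}\}+\sum_i2^{-i}\abs{u_i-u_i'},
\]
and let the distance to the empty set be $1$. Put
\[
 d_{s,n}(b,u)=n\max\bigl\{0,\ \dist\bigl((\pi b,(u_1,\ldots,u_{n-1},0,0,\ldots)),A_s\bigr)-2^{1-n}\bigr\}.
\]
This is a continuous function of $b,u_1,\ldots,u_{n-1}$. It vanishes for all $n$ if $(\pi b,u)\in A_s$, and tends to infinity with $n$ otherwise. Define a map $(b,u,t)\mapsto(b,u',w)$ of $B\times J\times(0,\infty)^I$ into itself by
\[
 w(s,n)=t(s,n)+d_{s,n}(b,u)\abs{u_n},\qquad
 u_n'=u_n\max\Bigl\{1,\ \max_{s\in S_n}\frac{d_{s,n}(b,u)}{w(s,n)}\Bigr\}.
\]
Here $\abs{u_n'}<1$ because $t>0$. Given any $(b,u',w)$, the second formula determines $u_1,u_2,\ldots$ successively and continuously. The first then determines $t$, and $t>0$ because $\abs{u_n'}<1$. Thus the map is a homeomorphism.

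If $(b,u)\in\Omega$ and $t\in V$, then $w(s,\cdot)=t(s,\cdot)$ for all $s$ in a member of $\mathcal F$, so $w\in V$. Conversely, let $w\in V$. Then $t\in V$, since $t\leqslant w$. Suppose that $(b,u)\notin\Omega$. The set $\{s:\sup_nw(s,n)\leqslant1\}$ belongs to $\mathcal F$, so it contains some $s$ with $(\pi b,u)\notin A_s$. For this $s$ we have $d_{s,n}(b,u)\abs{u_n}\leqslant1$ for large $n$, while $d_{s,n}(b,u)\to\infty$. Hence $u_n\to0$, and the hypothesis gives $(b,u)\in\Omega$, a contradiction. This completes Step~3.

Both $V$ and $J\cong\R^\N$ are factors of $W$. Multiplying by $W$ and using \eqref{eq:swindle} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:cut}
Let $F_1\subseteq F_2\subseteq\cdots$ be non-empty closed sets covering $X$, and let $F_0=\varnothing$. Then
\[
 C_p(X)\cong W\times\prod_{n\in\N}C_p(F_n|F_{n-1}).
\]
\end{proposition}

\begin{proof}
Let $B=\prod_nC_p(F_n|F_{n-1})$, and choose Dugundji operators $e_n\colon C(F_n)\to C(X)$. For $g=(g_n)\in B$ put $\sigma g=\sum_ne_ng_n$; on $F_m$ only the first $m$ terms can be non-zero. The map $\sigma$ is a homeomorphism of $B$ onto the space of functions on $X$ which are continuous on each $F_n$, with the pointwise topology. Its inverse is given recursively by $g_n=(f-\sum_{i<n}e_ig_i)|_{F_n}$. Thus $B'=\sigma^{-1}(C(X))$ is homeomorphic to $C_p(X)$.

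Let $\Pi=(0,\infty)^{\N\times\N}$. For $r\in\Pi$ put $\rho_n(r)=\sum_jr_{n,j}\in(0,\infty]$. Let $\Phi_n^r$ be the odd function on $\R$ which is affine between consecutive integers and satisfies $\Phi_n^r(j)=r_{n,1}+\cdots+r_{n,j}$ for $j\in\N$. The map $(r,t)\mapsto(r,\Phi_n^r(t))$ is a homeomorphism of $\Pi\times\R$ onto $\{(r,t):\abs t<\rho_n(r)\}$. Write $\Phi^rg=(\Phi_n^r\circ g_n)_n$. Then $(g,r)\mapsto(\Phi^rg,r)$ is a homeomorphism between
\begin{align*}
 \Omega&=\{(g,r)\in B\times\Pi:\Phi^rg\in B'\},\\
 \Omega'&=\{(g,r)\in B'\times\Pi:\abs{g_n(x)}<\rho_n(r)\text{ for all }n\in\N\text{ and }x\in F_n\}.
\end{align*}
We shall apply Lemma~\ref{lem:witness} to both sets.

Fix a countable base $\mathcal U$ of $X$ and a countable set $X_0\subseteq X$ whose intersection with each $F_n$ is dense in $F_n$. If $Q_{k,U}$ are $F_\sigma$-subsets of a Polish space, then
\begin{equation}\label{eq:cover}
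 \bigl\{p:\text{for every }k\in\N\text{, the sets }U\in\mathcal U\text{ with }p\in Q_{k,U}\text{ cover }X\bigr\}
\end{equation}
belongs to $\Gamma$. In Case~2, this is because we quantify universally over the analytic space $X$. In Case~1, the condition says that for each $k$, each of countably many compact sets has a finite cover of the stated kind.

A function $f$ which is continuous on each $F_n$ satisfies $f(U)\subseteq\overline{f(U\cap X_0)}$ for open $U$. So $f$ is continuous if and only if, for every $k$, the sets $U\in\mathcal U$ with $\operatorname{diam}f(U\cap X_0)\leqslant1/k$ cover $X$. For $f=\sigma\Phi^rg$, each value $f(x)$ is given by a continuous function of $r$ and finitely many values of the $g_n$. Hence $\Omega$ is defined by a condition of the form \eqref{eq:cover} on $(\pi g,r)$, where $\pi$ lists countably many evaluations. The same is true of $\Omega'$. Its defining condition says that, for every $n$, the space $X$ is covered by those $U\in\mathcal U$ for which some $j$ satisfies $\abs{g_n}\leqslant r_{n,1}+\cdots+r_{n,j}$ on $U\cap F_n\cap X_0$.

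Identify $J$ with $\Pi$ coordinatewise so that $[-\frac12,\frac12]$ corresponds to a subset of $(0,2^{-n-j})$ in the coordinate $(n,j)$. If $r$ corresponds to a null sequence, then $\sum_n\rho_n(r)<\infty$. The series $\sigma\Phi^rg$ then converges uniformly, so $(g,r)\in\Omega$ for every $g\in B$. Lemma~\ref{lem:witness} gives $\Omega\times W\cong B\times W$.

Now identify $J$ with $\Pi$ so that $[-\frac12,\frac12]$ corresponds to a subset of $(1,\infty)$ in each coordinate. If $r$ corresponds to a null sequence, then every $\rho_n(r)$ is infinite, so $(g,r)\in\Omega'$ for every $g\in B'$. Lemma~\ref{lem:witness} gives $\Omega'\times W\cong B'\times W$. Therefore $C_p(X)\times W\cong B\times W$, and \eqref{eq:absorb} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~D]
If $X\preceq Y$ and $Y\preceq X$, then $X$ is $\sigma$-compact exactly when $Y$ is. The same $W$ then serves for both spaces.

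(1) Let $\theta$ be a piecewise homeomorphism, with closed cover $(X_n)$, and put $F_n=X_1\cup\cdots\cup X_n$. Then $\theta$ maps each $F_n$ homeomorphically onto a closed subset of $Y$. Apply Proposition~\ref{prop:cut} to the sequences $(F_n)$ and $(\theta(F_n))$.

(2) Necessity is Proposition~\ref{prop:domination}. For sufficiency, let the closed cover $(X_n)$ witness $X\preceq Y$, and define $F_n$ as before. The space $C_p(F_n|F_{n-1})\cong C_p(X_n|X_n\cap F_{n-1})$ is a factor of $C_p(X_n)$, hence of $C_p(Y)$. So is $W$. By Proposition~\ref{prop:cut}, $C_p(X)^\N$ is a factor of $C_p(Y)^\N$. Now \eqref{eq:swindle} gives $C_p(Y)^\N\cong C_p(X)^\N\times C_p(Y)^\N$, and the conclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Corollary~B]
By Theorem~A, it suffices to show that the three relations are $\Stwo$. Borel sets, and hence Borel maps, are parametrised by a coanalytic set of codes, on which evaluation has both an analytic and a coanalytic definition \cite[Section~35.B]{Ke}. Thus a statement about closed sets $X,Y\subseteq\R^\N$ is $\Stwo$ if it has the following form: there are countably many closed sets and Borel maps such that, for all points of some Polish space, a Borel condition holds of these points, the closed sets, and the values of the maps.

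Continuity can be tested on convergent sequences, so both $X\cong Y$ and $X\preceq Y$ have this form. This settles (1). If $X$ is discrete, then $C_p(X)^\N\cong\R^\N$. If it is not, then $C_p(X)^\N$ contains a closed copy of $C_p(\omega+1)$ and is not Polish. Discreteness is a coanalytic property of $X$, so Theorem~D(2) settles (3).

For (2), let $\mathcal L$ be the standard Borel space of finitely supported signed measures on $\R^\N$, and let $H=[-\infty,\infty]^\N$. A continuous linear map $C_p(X)\to C_p(Y)$ has the form $f\mapsto(y\mapsto\nu_y(f))$, with $\nu_y\in\mathcal L$ supported in $X$. The map $y\mapsto\nu_y$ is Borel, because integration against a countable dense subset of $C(H)$ is a Borel injection of $\mathcal L$ into $\R^\N$.

A family $(\nu_y)$ of such measures comes from a continuous linear map if and only if the following two conditions hold whenever $y_n\to y$ in $Y$:
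\begin{itemize}
\item the union of the supports of the $\nu_{y_n}$ is relatively compact;
\item $\nu_{y_n}(f)\to\nu_y(f)$ for every $f\in C(H)$.
\end{itemize}
Necessity of the first condition is Arkhangel'ski\u{\i}'s lemma that, for a continuous linear map, the supports of the points of a compact set have functionally bounded union \cite[Section~6.8]{vM}. Sufficiency holds because, on a compact subset of $X$, every $f\in C(X)$ agrees with a member of $C(H)$. Finally, families $(\nu_y)$ and $(\mu_x)$ define mutually inverse maps exactly when $\sum_x\nu_y(\{x\})\mu_x=\delta_y$ for all $y\in Y$ and $\sum_y\mu_x(\{y\})\nu_y=\delta_x$ for all $x\in X$. So (2) also has the required form.
\end{proof}

\end{document}
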